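\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\D}{\mathsf D}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\mathtt{gap}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Mixing times of the 2D Edwards--Anderson spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study single-spin Glauber dynamics for the Edwards--Anderson spin glass on an $n\times n$ box or torus. For the low-temperature Ising ferromagnet with free or periodic boundary conditions, the inverse spectral gap is exponential in $n$. For the low-temperature spin glass, no upper bound better than this surface-order one was known.

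We show that for $\pm J$ or Gaussian couplings, at every temperature, and under free, periodic or any prescribed fixed boundary conditions, the inverse gap and the worst-case mixing time are at most $\exp(n^{1/2+o(1)})$ with high probability.

This follows from a deterministic inequality for planar Ising models of bounded degree with bounded couplings of arbitrary signs: up to polylogarithmic terms and factors, the logarithm of the inverse gap is at most the largest free energy of a pair of defects.
\end{abstract}

\maketitle

\section{Introduction}

The Edwards--Anderson (EA) spin glass~\cite{EA75} on a graph, at inverse temperature $\beta$, is the random probability measure on $\pm1$ spin configurations given by
\begin{equation}\label{eq:EA}
\mu(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}J_{xy}\sigma_x\sigma_y\Big)\,,
\end{equation}
where the couplings $J_{xy}$ are i.i.d.\ with a symmetric law. The standard choices are uniform signs (the $\pm J$ model) and standard Gaussians. We consider it on the torus $(\Z/n\Z)^2$ and on the box $\Lambda=\{1,\ldots,n\}^2$. A boundary condition for the box assigns a value $\zeta_y\in\{+1,-1,0\}$ to each site $y\notin\Lambda$ adjacent to $\Lambda$. This value is used as $\sigma_y$ in~\eqref{eq:EA}, so that $0$ stands for a free boundary.

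In heat-bath Glauber dynamics, each spin is resampled at rate $1$ from its conditional law under $\mu$ given the other spins. We write $\gap$ for the spectral gap of this chain and $\tmix$ for its total variation mixing time from the worst initial state (see~\S\ref{sec:dyn}).

For bounded couplings of any signs one has $\gap^{-1}\le e^{O(n)}$, by canonical paths that flip the spins row by row~\cite{Martinelli94}. For the low-temperature ferromagnet with free or periodic boundary conditions this is the right order (see, e.g.,~\cite{CGMS96}): reversing the magnetization requires a domain wall across the system, and every such wall costs order $n$.

Whether the spin glass has barriers of the same order is an old question. In the droplet theory of Fisher and Huse~\cite{FH88}, domain walls at scale $n$ cost $n^\theta$ and the barriers to moving them are of order $n^\psi$, where $\theta\le\psi\le1$ in two dimensions. Simulations give $\theta\approx-0.28$ for Gaussian couplings~\cite{KW18}, but there has been no agreement on $\psi$. Experiments~\cite{Dekker88} and an analysis of hierarchical lattices~\cite{DM04} point to a value at or near $1$. The value $\psi\approx0.64$ was conjectured in~\cite{MG08}, and the numerical bounds $0.25<\psi<0.54$ were reported in~\cite{AHM06}. To our knowledge, not even $\gap^{-1}\le e^{o(n)}$ had been proved at low temperature.

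Our main result shows that the spin glass has no surface-order slowdown at any temperature.

\begin{maintheorem}\label{thm:EA}
There is an absolute constant $C$ such that the following holds for every symmetric coupling law, every $n\ge3$ and every $\beta\ge0$. Consider the EA model on $(\Z/n\Z)^2$, or on $\Lambda$ with any deterministic boundary condition, and let $J_\star=\max|J_{xy}|$. With probability at least $1-Cn^{-10}$, Glauber dynamics satisfies
\begin{equation}\label{eq:main}
\max\{\gap^{-1},\tmix\}\le\exp\Big(C\log^3n+C\beta J_\star\sqrt n\,\log^{5/2}n\Big)\,.
\end{equation}
In particular, for every fixed $\beta$, with high probability $\tmix\le\exp(O(\sqrt n\log^{5/2}n))$ in the $\pm J$ model and $\tmix\le\exp(O(\sqrt n\log^3n))$ in the Gaussian model.
\end{maintheorem}

The constant $C$ does not depend on $\beta$, which may thus grow with $n$. In the language of droplet theory, an activated law $\log\gap^{-1}\approx\beta n^\psi$ must have $\psi\le\frac12$. The proof uses only the randomness of the signs, and holds conditionally on the magnitudes $|J_{xy}|$.

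Theorem~\ref{thm:EA} is derived from an inequality that involves no randomness. Place the spins on the faces of a graph $H=(V,E)$ of maximum degree $3$, embedded in the sphere or the torus, with a coupling $K_e\in\mathbb R$ across each edge $e$. On the sphere, one face is frozen and acts as the boundary condition. (The square lattice takes this form after adding bonds of coupling zero.) Give each set of edges $\omega\subset E$ the weight
\begin{equation}\label{eq:weight}
w(\omega)=\exp\Big(\sum_{e\notin\omega}K_e-\sum_{e\in\omega}K_e\Big)\,.
\end{equation}
Let $Z_0$ be the total weight of the sets that are the domain walls of some spin configuration. For $A\subset V$, let $Z(A)$ be the total weight of the sets whose vertices of odd degree, called \emph{defects}, are exactly $A$. Define the \emph{defect free energy}
\begin{equation}\label{eq:D}
\D=\max_{A\subset V,\ |A|\in\{0,2\}}\Big|\log\frac{Z(A)}{Z_0}\Big|\,.
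\end{equation}
On the sphere, $Z(\{u,v\})/Z_0$ is the factor by which the partition function changes when the couplings along a path from $u$ to $v$ are reversed. This is the disorder correlation of Kadanoff and Ceva~\cite{KC71}.

\begin{maintheorem}\label{thm:general}
There is an absolute constant $C$ such that the following holds. Suppose that $H$ has $N$ vertices, edges and faces in total, that every unfrozen face has at most $d$ sides, and that $|K_e|\le K_\star$ for all $e$. Then Glauber dynamics satisfies
\[
\gap^{-1}\le\exp\Big(Cd\,(\log N)^2\,\big(\log N+K_\star+\D\big)\Big)\,.
\]
\end{maintheorem}

\begin{remark}
Theorem~\ref{thm:general} is a planar converse to the inequality $\theta\le\psi$. If $\D\le n^{a+o(1)}$ for some $a\ge0$, with $d$ and $K_\star$ bounded, then $\log\gap^{-1}\le n^{a+o(1)}$. The linear dependence on $\D$ cannot be improved to $\D^{1-\varepsilon}$, since the low-temperature ferromagnet on the torus has $\D=O(n)$ and $\log\gap^{-1}\ge cn$.
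\end{remark}

\begin{remark}
We do not expect the exponent $\frac12$ in Theorem~\ref{thm:EA} to be sharp. It comes entirely from the equilibrium estimate $\D=O(\beta J_\star\sqrt{n\log n})$ of Proposition~\ref{prop:conc}. The prediction $\theta\le0$ suggests that $\D$ is at most polylogarithmic in $n$, and Theorem~\ref{thm:general} would then give quasi-polynomial mixing at every temperature. We do not prove such a bound on $\D$.
\end{remark}

The difficulty in proving Theorem~\ref{thm:general} is that $\D$ describes the Gibbs measure as a whole, whereas the gap is sensitive to every configuration, however unlikely. Frustration also rules out monotone couplings and censoring. A recursion over sub-boxes would require control of defects under boundary conditions that depend on the couplings, and gauge symmetry does not provide it. We avoid sub-boxes altogether. Instead, we move across the system a domain wall that is adapted to the current configuration, and is assembled from $O(\log^2N)$ pieces borrowed from auxiliary samples with defects.

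\subsection{Related work}
Rigorous bounds on the relaxation of disordered lattice spin systems have mostly concerned high temperature and the Griffiths regime, where most regions satisfy a spatial mixing condition~\cite{GZ96,CMM97}. Gillman and Randall~\cite{GR18} proved exponentially slow mixing for certain planar spin glasses with a few well-separated frustrated faces. Mean-field spin glasses mix exponentially slowly at low temperature~\cite{BJ18,Sellke25}. For the planar ferromagnet, polynomial mixing is known at criticality~\cite{LS12} and, very recently, at low temperature with plus boundary conditions~\cite{GG26}. Both results rely on monotonicity. The planar spin glass can be sampled exactly in polynomial time by Pfaffian methods~\cite{TM09}, but these do not bound the relaxation of the local dynamics.

Our proof uses several known ideas. Exchanging parts of the symmetric difference of two samples, and paying for the resulting defects, is the canonical path method of Jerrum and Sinclair~\cite{JS89,JS93}. It also underlies the analysis of the worm chain~\cite{CGHT16,TBP26}. The chains in those works may visit states with defects, which Glauber dynamics cannot do. Cutting a planar region along a spanning tree goes back to Lipton and Tarjan~\cite{LT79}. Lemma~\ref{lem:agg} is the path aggregation theorem of Chen, Hathcock, Hershkowitz and Ravi~\cite{CHHR25}. Finally, Proposition~\ref{prop:conc} is a version of the known gauge argument that bounds the variance of the free energy difference between periodic and antiperiodic boundary conditions (see~\cite{Stein14}).

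\section{Preliminaries}

Throughout, $C$ denotes an absolute constant whose value may change between occurrences. Paths and cycles are simple, and we often identify them with their edge sets.

\subsection{Ising models and domain walls}\label{sec:walls}
Let $H=(V,E)$ be a connected simple graph of maximum degree at most $3$, embedded in the sphere or the torus so that every face is an open disk. On the sphere one face is frozen to $+1$, and on the torus no face is frozen. Let $\Phi$ be the set of unfrozen faces. The parameters $N,d,K_\star$ are as in Theorem~\ref{thm:general}.

For $S\subset\Phi$, let $\delta S$ be the set of edges with exactly one side in $S$, and let $\cW=\{\delta S:S\subset\Phi\}$. For $\sigma\in\{\pm1\}^\Phi$, its set of domain walls is $\omega(\sigma)=\delta\{\varphi:\sigma_\varphi=-1\}$. If $\sigma^S$ denotes $\sigma$ with the spins in $S$ flipped, then $\omega(\sigma^S)=\omega(\sigma)\sd\delta S$. The Ising measure is
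\[
\mu(\sigma)=\frac{w(\omega(\sigma))}{mZ_0}\,,\qquad Z_0=\sum_{\omega\in\cW}w(\omega)\,,
\]
where $m=1$ on the sphere and $m=2$ on the torus, since $\sigma\mapsto\omega(\sigma)$ is $m$-to-one onto $\cW$.

Write $\partial\omega$ for the set of vertices of odd degree in $\omega\subset E$, and call $\omega$ \emph{even} if $\partial\omega=\emptyset$. As $H$ has maximum degree $3$, an even set is a union of vertex-disjoint cycles. Every element of $\cW$ is even. On the sphere the converse holds, and on the torus $\cW$ is a subgroup of index $4$ in the group of even sets under $\sd$.

\begin{lemma}\label{lem:regions}
Every $U\subset\Phi$ can be written as $U=R_1\sd\cdots\sd R_N$, where each $R_j\subset\Phi$ (possibly empty) is such that $\delta R_j$ is a union of at most two of the cycles of $\delta U$.
\end{lemma}

\begin{proof}
On the sphere, take for each cycle of $\delta U$ the faces on the side that does not contain the frozen face. On the torus, take the disk bounded by each contractible cycle. The noncontractible cycles are disjoint, so they all have the same nonzero homology class modulo $2$. Their number is even because $\delta U$ is a boundary. Pair them up and take an annulus bounded by each pair.

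The symmetric difference $U'$ of these sets has $\delta U'=\delta U$. Hence $U'=U$, or else we are on the torus and $U'=\Phi\setminus U$, in which case we add the set $\Phi$ to the list. At most $|V|/3+1\le N$ sets were used.
\end{proof}

\subsection{Defects and switching}
Recall that $Z(A)=\sum_{\omega:\partial\omega=A}w(\omega)$, and note that $Z(\emptyset)\ge Z_0$. An edge that lies in exactly one of $\omega,\omega'$ contributes the factor $e^{K_e}e^{-K_e}=1$ to $w(\omega)w(\omega')$. This gives the \emph{switching identity}
\begin{equation}\label{eq:switch}
w(\omega)\,w(\omega')=w(\omega\sd\Gamma)\,w(\omega'\sd\Gamma)\qquad\text{whenever }\Gamma\subset\omega\sd\omega'\,.
\end{equation}
A standard consequence is that two defects control any number of them.

\begin{lemma}\label{lem:many}
If $A\subset V$ and $|A|=2j$, then $Z(A)\le e^{\D}(Ne^{\D})^jZ_0$.
\end{lemma}

\begin{proof}
For $j=0$ this follows from~\eqref{eq:D}. For $j\ge1$, fix $u\in A$. If $\partial\omega=A$ and $\partial\omega'=\emptyset$, then $\omega\sd\omega'$ contains a path $P$ from $u$ to another vertex $v\in A$. Choose $P$ as a function of $\omega\sd\omega'$. The map $(\omega,\omega')\mapsto(\omega\sd P,\omega'\sd P)$ preserves the symmetric difference, so it is injective. By~\eqref{eq:switch},
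\[
Z(A)Z(\emptyset)\le\sum_{v\in A\setminus\{u\}}Z(A\setminus\{u,v\})\,Z(\{u,v\})\,.
\]
Since $Z(\{u,v\})\le e^{\D}Z_0\le e^{\D}Z(\emptyset)$, the claim follows by induction.
\end{proof}

\subsection{Glauber dynamics}\label{sec:dyn}
The heat-bath dynamics flips the spin at $\varphi\in\Phi$ at rate $c(\sigma,\varphi)=\mu(\sigma^\varphi)/(\mu(\sigma)+\mu(\sigma^\varphi))$, which is at least $\frac12e^{-2dK_\star}$. Its spectral gap is the infimum of $\cE(f,f)/\Var_\mu f$ over nonconstant $f$, where
\[
\cE(f,f)=\frac12\sum_{\sigma}\sum_{\varphi\in\Phi}\mu(\sigma)c(\sigma,\varphi)\big(f(\sigma^\varphi)-f(\sigma)\big)^2\,.
\]
We will use the following consequence of the lower bound on the rates:
\begin{equation}\label{eq:g}
\E_\mu[g_f]\le4e^{2dK_\star}\cE(f,f)\,,\qquad\text{where}\quad g_f(\sigma)=\sum_{\varphi\in\Phi}\big(f(\sigma^\varphi)-f(\sigma)\big)^2\,.
\end{equation}
The mixing time $\tmix$ is the first time at which the law of the chain is within total variation distance $\frac14$ of $\mu$, from every initial state. It satisfies (see~\cite[Chapter~20]{LPW09})
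\begin{equation}\label{eq:tmix}
\tmix\le\gap^{-1}\log\big(4/\min_\sigma\mu(\sigma)\big)\,.
\end{equation}

\subsection{Two combinatorial lemmas}
The first lemma turns an arbitrary family of paths into a forest whose branches change paths only a few times. It is, up to constants, the main theorem of~\cite{CHHR25}. We include a short version of their proof.

\begin{lemma}[\cite{CHHR25}]\label{lem:agg}
Let $\emptyset\ne\rho\subset V$. For each $x\notin\rho$, let $P_x$ be a path that starts at $x$ and meets $\rho$ exactly at its last vertex. There is a spanning forest $T$ of $H$, each of whose components contains exactly one vertex of $\rho$, with the following property. For every $x\notin\rho$, the path $T_x$ in $T$ from $x$ to $\rho$ is a concatenation of at most
\[
L:=1+\log_{4/3}N
\]
subpaths of the paths $(P_y)_{y\notin\rho}$.
\end{lemma}

\begin{proof}
We proceed in rounds. Each \emph{active} vertex $x$ holds an initial segment $Q_x$ of $P_x$ that avoids $\rho$, and the segments of active vertices are pairwise vertex-disjoint. Initially every $x\notin\rho$ is active and $Q_x=\{x\}$.

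In each round, first lengthen the segments one vertex at a time, keeping these properties, for as long as possible. After this, for each active $x$, the vertex that follows $Q_x$ on $P_x$ lies either in $\rho$ or in $Q_{b(x)}$ for some active $b(x)\ne x$. Next, color the active vertices red and blue. Retire every red $x$ whose next vertex is in $\rho$, and every red $x$ for which $b(x)$ is blue. A uniformly random coloring retires each $x$ with probability at least $\frac14$, so we may choose a coloring that retires at least a quarter of the active vertices. Thus no active vertex remains after at most $L$ rounds.

For $v\notin\rho$, let $t(v)$ be the last round in which $v$ belongs to the segment of an active vertex, and call that vertex $x(v)$. Then $x(v)$ is retired in round $t(v)$. Define the parent $p(v)$ to be the successor of $v$ on $P_{x(v)}$.

Suppose that $p(v)\notin\rho$. If $p(v)\in Q_{x(v)}$ at the end of round $t(v)$, then $t(p(v))\ge t(v)$, and equality implies $x(p(v))=x(v)$. Otherwise $p(v)$ lies in the segment of $b(x(v))$, which is blue and stays active, so $t(p(v))>t(v)$. Hence, as we follow parents, $t$ never decreases, and while it is constant we advance along a single path $P_y$. We therefore reach $\rho$ after traversing at most $L$ subpaths, and the edges $\{v,p(v)\}$ form the required forest.
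\end{proof}

The second lemma is the usual logarithmic bound on the cutwidth of a tree. Recall that the \emph{cycle rank} of a multigraph is the least number of edges whose removal leaves a forest.

\begin{lemma}\label{lem:order}
Let $G$ be a multigraph with at most $N$ vertices, maximum degree at most $d$ and cycle rank at most $c$. Its vertices can be ordered so that at most $d\log_2N+c$ edges leave each initial segment.
\end{lemma}

\begin{proof}
Remove at most $c$ edges to obtain a forest, and list its components one after another. It suffices to prove the bound $d\log_2s$ for a tree with $s$ vertices, and this is trivial for $s=1$. For $s\ge2$, list first a vertex $z$ whose removal leaves components of size at most $s/2$. Then list these components one after another, each ordered by induction. An edge that leaves an initial segment is either incident to $z$ or lies in the one component that is partially listed. There are at most $d+d\log_2(s/2)=d\log_2s$ such edges.
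\end{proof}

\section{Mixing in terms of the defect free energy}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}.

\subsection*{Proof idea}
The domain walls of two independent samples differ on disjoint cycles. By~\eqref{eq:switch}, exchanging a cycle between the samples costs nothing, but it flips an entire region of spins at once. To flip these spins one at a time, we must pass through configurations in which an extra wall cuts across the region. A wall prescribed in advance may cost an amount proportional to its length.

An auxiliary sample with defects at $x$ and at a fixed vertex $r$ supplies a better wall. Whatever the current configuration is, it differs from this sample along a path from $x$ to $r$. Any piece of that path can be exchanged between the two at the price of two more defects in the auxiliary sample, regardless of its length. The paths that come from different $x$ cross each other arbitrarily, but Lemma~\ref{lem:agg} rearranges them into a spanning forest whose branches have $O(\log N)$ pieces each. By planar duality, the region can then be swept by walls that use $O(\log N)$ branches at a time.

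\subsection{Switchable walls}
Fix $r\in V$ and let $I=\{0\}\cup(V\setminus\{r\})$. Put $A_0=\emptyset$, and for $x\in V\setminus\{r\}$ put $A_x=\{x,r\}$ and $Z_x=Z(A_x)$. By~\eqref{eq:D},
\begin{equation}\label{eq:Zi}
Z_i\ge e^{-\D}Z_0\qquad\text{for all }i\in I\,.
\end{equation}
A \emph{family of replicas} is a collection $\tau=(\tau_i)_{i\in I}$ of edge sets with $\partial\tau_i=A_i$. Let $\mathbf P$ be the law under which the $\tau_i$ are independent, $\tau_0$ has law $w(\cdot)/Z_0$ on $\cW$, and $\tau_x$ has law $w(\cdot)/Z_x$ on $\{\omega:\partial\omega=A_x\}$.

\begin{definition}
A \emph{strand} of a set $B\subset E$ is a path in $B$ all of whose internal vertices have degree $2$ in $B$. Let $\omega\in\cW$ and let $\tau$ be a family of replicas. An even set $\Gamma$ is \emph{$k$-switchable for $(\omega,\tau)$} if it is an edge-disjoint union of at most $k$ paths, each of which is either a single edge or a strand of $\omega\sd\tau_i$ for some $i\in I$.
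\end{definition}

Note that a subpath of a strand is a strand. The proof rests on two propositions. The first says that adding a switchable wall to a sample cannot concentrate much mass on any one configuration.

\begin{proposition}\label{prop:switch}
For every $\eta\in\cW$ and every $k\ge1$,
\[
\sum_{\omega\in\cW}w(\omega)\,\mathbf P\big(\omega\sd\eta\text{ is $k$-switchable for }(\omega,\tau)\big)\le\big(N^6e^{4\D+2K_\star}\big)^k\,w(\eta)\,.
\]
\end{proposition}

The second is deterministic, and says that regions can be swept by switchable walls. Set
\begin{equation}\label{eq:k}
b=d\log_2N+4\,,\qquad k_\star=\lfloor8bL\rfloor\le Cd(\log N)^2\,.
\end{equation}

\begin{proposition}\label{prop:sweep}
Let $\omega\in\cW$ and let $\tau$ be any family of replicas. Let $R\subset\Phi$ be such that $\delta R$ is a union of at most two of the cycles of $\omega\sd\tau_0$. Then the faces of $R$ can be ordered so that, for every initial segment $S$, the set $\delta S$ is $k_\star$-switchable for $(\omega,\tau)$.
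\end{proposition}

We first deduce the theorem from these propositions.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:general}}}]
Fix a function $f$ and let $\sigma,\sigma'$ be independent samples of $\mu$. Let $U=\{\varphi:\sigma_\varphi\ne\sigma'_\varphi\}$, so that $\sigma'=\sigma^U$ and $\delta U=\omega(\sigma)\sd\omega(\sigma')$. Choose $R_1,\ldots,R_N$ as in Lemma~\ref{lem:regions}, as a function of $U$ alone. Put $U_j=R_1\sd\cdots\sd R_j$, with $U_0=\emptyset$. By Cauchy--Schwarz,
\[
\Var_\mu f=\frac12\E\big(f(\sigma')-f(\sigma)\big)^2\le\frac N2\sum_{j=1}^N\E\big(f(\sigma^{U_j})-f(\sigma^{U_{j-1}})\big)^2\,.
\]
Consider the map that flips the set $U_{j-1}$ in both $\sigma$ and $\sigma'$. It leaves $U$ unchanged, so it is an involution and does not change $R_j$. Since $\delta U_{j-1}\subset\delta U$, it preserves $\mu\otimes\mu$ by~\eqref{eq:switch}. Therefore
\begin{equation}\label{eq:var1}
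\Var_\mu f\le\frac N2\sum_{j=1}^N\E\big(f(\sigma^{R_j})-f(\sigma)\big)^2\,.
\end{equation}

Let $\tau_0=\omega(\sigma')$, and sample the remaining replicas independently of $(\sigma,\sigma')$. Then $\tau$ has law $\mathbf P$ and is independent of $\sigma$. Proposition~\ref{prop:sweep} applies to $\omega(\sigma)$, $\tau$ and $R_j$. Let $\emptyset=S_0\subset\cdots\subset S_\ell=R_j$ be the initial segments of the ordering it provides. Consecutive sets differ by one face, so with $g_f$ as in~\eqref{eq:g},
\begin{align*}
\big(f(\sigma^{R_j})-f(\sigma)\big)^2&\le N\sum_{i=0}^{\ell-1}g_f(\sigma^{S_i})\\
&\le N\sum_{S\subset\Phi}g_f(\sigma^S)\,\one\{\delta S\text{ is $k_\star$-switchable for }(\omega(\sigma),\tau)\}\,.
\end{align*}
Take expectations and index the last sum by $\xi=\sigma^S$, for which $\delta S=\omega(\sigma)\sd\omega(\xi)$. As $\omega(\sigma)$ has law $w(\cdot)/Z_0$ on $\cW$, the expectation of that sum equals
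\[
\sum_{\xi}g_f(\xi)\sum_{\omega\in\cW}\frac{w(\omega)}{Z_0}\,\mathbf P\big(\omega\sd\omega(\xi)\text{ is $k_\star$-switchable for }(\omega,\tau)\big)\,.
\]
Let $M=(N^6e^{4\D+2K_\star})^{k_\star}$. By Proposition~\ref{prop:switch}, the inner sum is at most $Mw(\omega(\xi))/Z_0\le2M\mu(\xi)$. Combining this with~\eqref{eq:var1} and~\eqref{eq:g} gives
\[
\Var_\mu f\le N^3M\,\E_\mu[g_f]\le4N^3e^{2dK_\star}M\,\cE(f,f)\,.
\]
The theorem now follows from~\eqref{eq:k}.
\end{proof}

\subsection{The cost of a switchable wall}
The proof is an encoding argument. The main point is that the pieces of the wall can be recovered after all of them have been exchanged at once.

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:switch}}}]
Take a decomposition of a $k$-switchable set into paths as in the definition, and call these paths \emph{pieces}. Orient each piece. Label it either by an index $i\in I$ such that it is a strand of $\omega\sd\tau_i$, or by $*$ if it is a single edge. The \emph{code} of the decomposition is the list that records, for each piece, its label, its first oriented edge and its last vertex. The number of codes is at most $(2N^3+1)^k\le N^{4k}$.

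Fix a code $\kappa$. Let $I_\kappa\subset I$ be the set of labels other than $*$ that it uses, and let $k_i\ge1$ be the number of pieces with label $i\in I_\kappa$. Let $\mathcal X$ be the set of tuples $(\omega,(t_i)_{i\in I_\kappa})$, with $\omega\in\cW$ and $\partial t_i=A_i$, for which $\Gamma:=\omega\sd\eta$ has a decomposition with code $\kappa$ when $\tau_i=t_i$ for $i\in I_\kappa$. Whether such a decomposition exists does not depend on the other replicas. By a union bound over codes, it suffices to show that
\begin{equation}\label{eq:onecode}
\sum_{(\omega,t)\in\mathcal X}w(\omega)\prod_{i\in I_\kappa}\frac{w(t_i)}{Z_i}\le\big(N^2e^{4\D+2K_\star}\big)^k\,w(\eta)\,.
\end{equation}

For $(\omega,t)\in\mathcal X$, the decomposition is determined by $\Gamma$ and $\kappa$, since $\Gamma$ is a union of disjoint cycles. Let $\Gamma_i$ be the union of the pieces with label $i$, and put
\[
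\tilde t_i=t_i\sd\Gamma_i\qquad(i\in I_\kappa)\,.
\]
The set $B_i=\partial\Gamma_i$ is determined by $\kappa$ and has at most $2k_i$ elements, and $\partial\tilde t_i=A_i\sd B_i$.

We claim that the map $(\omega,t)\mapsto\tilde t$ is injective on $\mathcal X$. Let $Q$ be a piece with label $i\in I_\kappa$, and let $v$ be an internal vertex of $Q$. The set $\Gamma$ is even and $v$ has degree at most $3$, so the only edges of $\Gamma$ at $v$ are the two edges of $Q$. Now
\[
\eta\sd\tilde t_i=(\omega\sd t_i)\sd(\Gamma\setminus\Gamma_i)\,,
\]
so $\eta\sd\tilde t_i$ and $\omega\sd t_i$ have the same edges at $v$. Since $Q$ is a strand of $\omega\sd t_i$, these are exactly the two edges of $Q$. We can thus recover $Q$ by starting with its first oriented edge and following $\eta\sd\tilde t_i$ until its last vertex. The pieces with label $*$ are listed in $\kappa$. Hence $\tilde t$ determines $\Gamma$ and all the $\Gamma_i$, and with them $\omega$ and $t$, as claimed.

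The sets $\Gamma_i$ are pairwise disjoint and $\Gamma_i\subset\omega\sd t_i$, so we may apply~\eqref{eq:switch} to them one after another. This replaces each $t_i$ by $\tilde t_i$, and replaces $\omega$ by a set that differs from $\eta$ only on the at most $k$ edges with label $*$. Consequently,
\[
w(\omega)\prod_{i\in I_\kappa}w(t_i)\le e^{2K_\star k}\,w(\eta)\prod_{i\in I_\kappa}w(\tilde t_i)\,.
\]
By injectivity, the left-hand side of~\eqref{eq:onecode} is at most
\[
e^{2K_\star k}\,w(\eta)\prod_{i\in I_\kappa}\frac{Z(A_i\sd B_i)}{Z_i}\,.
\]
Finally, $|A_i\sd B_i|\le2k_i+2\le4k_i$, so Lemma~\ref{lem:many} and~\eqref{eq:Zi} give
\[
\frac{Z(A_i\sd B_i)}{Z_i}\le e^{2\D}(Ne^{\D})^{2k_i}\le(N^2e^{4\D})^{k_i}\,.
\]
Since $\sum_ik_i\le k$, this proves~\eqref{eq:onecode}.
\end{proof}

\subsection{Sweeping a region}
We construct a forest out of the replicas, order the faces using the edges that the forest leaves unused, and then count the pieces of each wall.

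\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:sweep}}}]
\emph{(i) The forest.} Let $\rho$ consist of $r$ and the vertices of $\delta R$. For $x\notin\rho$, the set $\omega\sd\tau_x$ has exactly two vertices of odd degree, $x$ and $r$, so it contains a path from $x$ to $r$. The internal vertices of this path have even degree in $\omega\sd\tau_x$, and hence degree $2$. The path is therefore a strand. Let $P_x$ be its part up to the first visit to $\rho$, and let $T$ be the forest given by Lemma~\ref{lem:agg}. Every edge of $T$ has an endpoint outside $\rho$, so $T$ is disjoint from $\delta R$. Put
\[
E'=E\setminus(T\cup\delta R)\,.
\]

\emph{(ii) The ordering.} For $B\subset E$, let $B^*$ be the multigraph whose vertices are all the faces of $H$, and which has an edge joining the two sides of each $e\in B$. We claim that $(E')^*$ has cycle rank at most $4$.

The spanning subgraph $T\cup\delta R$ has at most three components. After adding at most two edges of $H$, it therefore contains a spanning tree $T_0$ of $H$. The complement of a tree in the surface is connected, so $(E\setminus T_0)^*$ is connected. It has $|E|-|V|+1$ edges, so by Euler's formula its cycle rank is $0$ on the sphere and $2$ on the torus. All but at most two edges of $E'$ lie in $E\setminus T_0$, which proves the claim.

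The subgraph of $(E')^*$ induced on $R$ has maximum degree at most $d$. Order $R$ by applying Lemma~\ref{lem:order} to this subgraph. Let $S$ be an initial segment and put $\Gamma=\delta S$. An edge of $\Gamma\cap E'$ has one side in $S$ and is not in $\delta R$, so its other side is in $R\setminus S$. Hence
\[
|\Gamma\cap E'|\le d\log_2N+4=b\,.
\]

\emph{(iii) The pieces.} We decompose $\Gamma\cap E'$, $\Gamma\cap T$ and $\Gamma\cap\delta R$ separately, using that every vertex has degree $0$ or $2$ in $\Gamma$. The set $\Gamma\cap E'$ is split into at most $b$ single edges.

The set $\Gamma\cap T$ is a union of vertex-disjoint paths. Cut these paths at the vertices of $\rho$. Each resulting path lies in one component of $T$, so it has at most one endpoint in $\rho$. At an endpoint $v\notin\rho$, the second edge of $\Gamma$ is in neither $T$ nor $\delta R$. Thus $v$ is an endpoint of an edge of $\Gamma\cap E'$. Different paths have different such endpoints, so there are at most $2b$ paths. A path in a rooted tree is an edge-disjoint union of at most two paths directed towards the root, and each of these lies in some $T_x$. It follows that $\Gamma\cap T$ splits into at most $4bL$ subpaths of the paths $P_y$, and each of these is a strand of the corresponding $\omega\sd\tau_y$.

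The components of $\Gamma\cap\delta R$ are arcs of the cycles of $\delta R$, together with at most two whole cycles. At an endpoint of an arc, the second edge of $\Gamma$ lies in $E'$ or in $T$. This vertex is thus an endpoint of one of the at most $b$ edges of $\Gamma\cap E'$, or the endpoint in $\rho$ of one of the at most $2b$ paths above. There are then at most $4b$ endpoints, and so at most $2b$ arcs. Split each whole cycle into two paths. All these arcs and paths lie in the even set $\omega\sd\tau_0$, so they are strands of it.

Altogether we have used at most $b+4bL+2b+4\le8bL$ pieces, so $\Gamma$ is $k_\star$-switchable.
\end{proof}

\section{Mixing under random signs}\label{sec:EA}

It remains to put the EA model in the form of \S\ref{sec:walls} and to estimate its defect free energy.

\subsection{The square lattice}
For the box, let $H_0$ be the grid on $\{\frac12,\frac32,\ldots,n+\frac12\}^2$. Its bounded faces are the sites of $\Lambda$, and we freeze its outer face. For the torus, let $H_0$ be the dual torus. An edge $e$ of $H_0$ that crosses the bond $xy$ receives the coupling $K_e=\beta J_{xy}$, or $K_e=\beta J_{xy}\zeta_y$ if $y$ is a boundary site.

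Split every vertex of degree $4$ into two vertices. One keeps the north and west edges, the other keeps the south and east edges, and they are joined by a new edge of coupling zero. This amounts to adding diagonal bonds of strength zero, so it changes neither $\mu$ nor the dynamics. The resulting graph $H$ is as in \S\ref{sec:walls}, with
\begin{equation}\label{eq:params}
d\le6\,,\qquad N\le6(n+1)^2\,,\qquad K_\star\le\beta J_\star\,.
\end{equation}

\subsection{Concentration of the defect free energy}

\begin{proposition}\label{prop:conc}
Conditionally on the magnitudes $|J_{xy}|$, with probability at least $1-Cn^{-10}$,
\[
\D\le20\,\beta J_\star\sqrt{n\log n}+\log4\,.
\]
\end{proposition}

\begin{proof}
Assume $\beta J_\star>0$, as otherwise $\D\le\log4$. Given the magnitudes, the nonzero couplings $K_e$ have independent uniform signs. Write $Z_0(K)$ to indicate the dependence on the couplings. For $\gamma\subset E$, let $K^\gamma$ be obtained from $K$ by reversing the signs on $\gamma$. By~\eqref{eq:weight},
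\begin{equation}\label{eq:gauge}
\sum_{\omega\in\cW}w(\omega\sd\gamma)=Z_0(K^\gamma)\,.
\end{equation}

Fix $A\subset V$ with $|A|\in\{0,2\}$. The family $\{\omega:\partial\omega=A\}$ is a single coset of $\cW$ for the box, and a union of four cosets for the torus. Each of these cosets has a deterministic representative $\gamma$ that contains at most $3n$ edges of $H_0$. Indeed, for the box take a path joining the vertices of $A$ that uses at most $2n$ such edges. For the torus take such a path with at most $n$ edges of $H_0$, and add modulo $2$ any subset of one horizontal and one vertical noncontractible cycle, each with $n$ edges of $H_0$. (If $A=\emptyset$, the path is empty.)

For such a $\gamma$, condition also on the signs outside $\gamma$, and regard
\[
X_\gamma=\log Z_0(K^\gamma)-\log Z_0(K)
\]
as a function of the at most $3n$ signs of the nonzero couplings in $\gamma$. Reversing all of these signs turns $X_\gamma$ into $-X_\gamma$, so $X_\gamma$ has mean zero. Reversing one of them changes each logarithm by at most $2\beta J_\star$. By the bounded differences inequality~\cite{McD89},
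\[
\P(|X_\gamma|>s)\le2\exp\Big(-\frac{2s^2}{3n(4\beta J_\star)^2}\Big)=2\exp\Big(-\frac{s^2}{24\,n\beta^2J_\star^2}\Big)\,.
\]
For $s=20\beta J_\star\sqrt{n\log n}$ this is at most $2n^{-16}$. There are $O(n^4)$ choices of $A$ and of the coset. Hence, with probability at least $1-Cn^{-10}$, we have $|X_\gamma|\le s$ for all the chosen representatives. On this event,~\eqref{eq:gauge} gives $e^{-s}Z_0\le Z(A)\le4e^sZ_0$ whenever $|A|\in\{0,2\}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:EA}}}]
On the event in Proposition~\ref{prop:conc}, Theorem~\ref{thm:general} and~\eqref{eq:params} give
\[
\log\gap^{-1}\le C(\log n)^2\big(\log n+\beta J_\star\sqrt{n\log n}\,\big)\,,
\]
which is the bound on $\gap^{-1}$ in~\eqref{eq:main}. Since $\log(4/\min_\sigma\mu(\sigma))\le Cn^2(1+\beta J_\star)$, the bound on $\tmix$ follows from~\eqref{eq:tmix} after increasing $C$. Finally, $J_\star=1$ in the $\pm J$ model, and in the Gaussian model $J_\star\le5\sqrt{\log n}$ with probability $1-O(n^{-10})$.
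\end{proof}

\end{document}
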